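\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\interior}{\operatorname{int}}

\title[Completely invariant Fatou components]{Completely invariant Fatou components,\\ wandering continua,\\ and Baker's question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1975, Baker asked whether a completely invariant Fatou component of a transcendental entire function must be the whole Fatou set. He also stated that such a component contains all critical values, and that the function is univalent on every other component. His proofs rest on an argument that is now known to be flawed.

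We answer Baker's question in the negative and show that both statements are false. For every $d\geq 2$, we construct an entire function that has a completely invariant Fatou component and maps a wandering domain with degree $d$. Up to a homeomorphism of the plane, any full continuum with interior can occur as a wandering continuum of such a function, with its boundary in the Julia set. Hence the restrictions that Rempe found for Julia continua of disjoint-type functions do not follow from complete invariance alone. We also give a simple example in which a completely invariant component coexists with a second invariant one.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $f\colon\C\to\C$ be a transcendental entire function. Its \emph{Fatou set} $F(f)$ is the largest open set on which the iterates $f^n$ form a normal family, and its \emph{Julia set} is $J(f)=\C\setminus F(f)$. A component of $F(f)$ is a \emph{wandering domain} if it is not eventually periodic. A periodic component on which the iterates tend to infinity is a \emph{Baker domain}. We refer to \cite{Ber} for background.

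\begin{defn}[Complete invariance]
A component $U$ of $F(f)$ is \emph{completely invariant} if $f^{-1}(U)=U$.
\end{defn}

In this case $J(f)=\partial U$, so $U$ is a transcendental counterpart of the basin of infinity of a polynomial. The best understood examples are the functions \emph{of disjoint type}, which are hyperbolic and have connected Fatou set. All singular values of such a function lie in $U$, and $f$ is injective on each component $C$ of the Julia set. Rempe \cite{Rem} has shown that the continua $C\cup\{\infty\}$ always have span zero, and that they include all arc-like continua having a terminal point.

How much of this picture is due to complete invariance alone? The classical answer is given by three statements of Baker \cite{Ba70,Ba75} about a transcendental entire function $f$ with a completely invariant Fatou component $U$.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} No other Fatou component is completely invariant.
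\item\label{B2} Every critical value of $f$ belongs to $U$.
\item\label{B3} The function $f$ is univalent on every Fatou component other than $U$.
\end{enumerate}
Baker \cite{Ba75} went on to ask whether there can be any other component at all; see also \cite{Ber,BE}. Eremenko and Lyubich \cite{EL} showed that there cannot when $f$ has only finitely many singular values.

Duval later noticed an error in the topological argument behind \ref{B1}--\ref{B3}. Rempe and Sixsmith \cite{RS} showed that this argument cannot be repaired: there are infinitely many disjoint simply connected domains whose preimages under $e^z+z$ are all connected. They also recovered many of the affected results under additional hypotheses, such as finiteness of the singular set. Their domains are not Fatou components, so the example does not decide the dynamical statements. To our knowledge, these statements and Baker's question have remained open for general entire functions. We settle the question and two of the three statements.

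\begin{thm}[Critical values outside a completely invariant component]\label{thm:main}
For every $d\geq2$, there is a transcendental entire function $f$ that has a completely invariant Fatou component $U$ and a wandering domain $W$ such that $f\colon W\to f(W)$ is a proper map of degree $d$.

In particular, $F(f)\neq U$, and statements \ref{B2} and \ref{B3} are false.
\end{thm}

The construction also allows us to prescribe the topology of the set that is split off from $U$. A plane continuum is \emph{full} if its complement is connected.

\begin{thm}[Prescribed wandering continua]\label{thm:continua}
Let $X\subset\C$ be a full continuum with non-empty interior. The function $f$ in Theorem~\ref{thm:main} can be chosen so that, for some homeomorphism $\theta\colon\C\to\C$,
\begin{enumerate}[(a)]
\item $\theta(\partial X)\subset J(f)$;
\item the forward images of $\theta(X)$ are pairwise disjoint and tend to infinity;
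\item every component of $\theta(\interior X)$ is a wandering domain, and $f(W)$ is one of them.
\end{enumerate}
\end{thm}

Thus a completely invariant component can coexist with wandering domains that are bounded by pseudo-circles, or that form Lakes of Wada. Its boundary can contain circles and triods, neither of which has span zero.

If one only wishes to answer Baker's question, there is a much simpler example. Here the additional component is invariant.

\begin{thm}[A second invariant component]\label{thm:simple}
There is a transcendental entire function with two distinct invariant Baker domains, one of which is completely invariant.
\end{thm}

By contrast, a counterexample to \ref{B2} must have a topologically complicated Julia set. This follows from the next statement, which is the case in which Baker's reasoning is sound; compare \cite{RS}.

\begin{prop}[No curves to infinity]\label{prop:nocurves}
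Let $U$ be a completely invariant Fatou component of a transcendental entire function. Then no critical value can be connected to infinity by a curve in $\C\setminus U$.
\end{prop}

\begin{remark}
We do not decide \ref{B1}. Nor do we decide whether a completely invariant component can coexist with a further attracting basin. Our construction uses in an essential way that $f$ is univalent along the forward orbit of $f(W)$.
\end{remark}

\subsection*{Idea of the proof}
We start from the function $z+10+e^{-z}$, a variant of an example of Fatou \cite{Fat}; see also \cite[Section~2.2]{BR}. It acts almost as a translation on a right half-plane that contains all of its critical values. We place a copy of $X$ around $d-1$ of these values. To separate $X$ from $U$, we add infinitely many entire functions, each of which is small outside a thin tract that ends near a distant forward image of $X$.

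These tracts have to reach $X$, so at each stage we must keep a curve $\eta$ from $X$ to infinity in reserve. The lifts of $\eta$ cut the plane into $d$ sectors, which is exactly the obstruction to complete invariance in Proposition~\ref{prop:nocurves}. The key step, Proposition~\ref{prop:winding}, shows that any two preimages of a fixed small disc in $U$ can be moved into the same sector by changing $\eta$. The new curve spirals around $X$ and a distant group of critical values. We then join the two points by a path, and protect this path from all later changes.

Using curves that wind between critical values to join preimage components is the mechanism of \cite{RS}. What is needed here in addition is to make this mechanism compatible with the dynamics, while controlling every singular value that the construction creates. Our way of forcing $\partial X$ into the Julia set follows Boc Thaler \cite{BT} and Mart\'i-Pete, Rempe and Waterman \cite{MRW}. The functions with thin tracts are variants of classical examples defined by Cauchy integrals; compare \cite{RemApprox}.

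\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects facts about singular values and connected preimages. In Section~\ref{sec:tracts} we construct the functions with thin tracts and deduce Theorem~\ref{thm:simple}. Section~\ref{sec:fatou} studies perturbations of Fatou's function, and Section~\ref{sec:winding} contains the key topological step. Theorems~\ref{thm:main} and~\ref{thm:continua} are proved in Section~\ref{sec:construction}.

\subsection*{Basic notation}
The open disc of radius $r$ around $z$ is denoted by $B(z,r)$. A \emph{ray} is a properly embedded copy of $[0,\infty)$ in $\C$, and a \emph{line} is a properly embedded copy of $\R$. A ray is \emph{upright} if it consists of finitely many straight segments followed by a vertical half-line pointing upwards. A \emph{Jordan half-plane} is the closure of one of the two complementary components of a line. Paths are concatenated from left to right. For a $C^1$ function $h\colon\C\to\C$ we write
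\[ \|h\|:=\sup_{z\in\C}\,(1+|z|^2)\bigl(|h(z)|+|Dh(z)|\bigr), \]
where $|Dh|$ is the operator norm of the real derivative.

\section{Preliminaries}\label{sec:prelim}

We use three standard facts about a transcendental entire function $f$.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $\Omega$ is a domain, then every component of $f^{-1}(\Omega)$ has dense image in $\Omega$. This is a consequence of Gross's star theorem \cite[Chapter~XI]{Nev}.
\item\label{F2} If $K$ is compact with connected complement, then $\C\setminus f^{-1}(K)$ has no bounded components. This follows from \ref{F1}.
\item\label{F3} Every unbounded Fatou component of $f$ is simply connected \cite{Ba75}; see also \cite{Ber}. This result does not depend on the flawed argument.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:nocurves}]
Otherwise there are a critical point $c$ and a ray $\eta\subset\C\setminus U$ starting at $f(c)$. Take two lifts of $\eta$ that leave $c$ in different directions, and extend them maximally. Both tend to infinity. By \ref{F2}, applied to subarcs of $\eta$, they meet only at $c$. So they form a line that is disjoint from $U$. Each side of this line contains a component of $f^{-1}(\C\setminus\eta)$, and hence meets $f^{-1}(U)=U$ by \ref{F1}. This is impossible, as $U$ is connected.
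\end{proof}

\subsection*{Singular values}
We call a transcendental entire function \emph{tame} if it has no finite asymptotic values and maps only finitely many critical points into any bounded set. A tame function is a covering map over the complement of its critical values. If $D$ is a closed Jordan disc with no critical values on $\partial D$, then every component of $f^{-1}(D)$ is a closed Jordan disc, and is mapped onto $D$ as a finite branched covering; compare \cite[Section~2]{BFR}.

\begin{lem}[A criterion for tameness]\label{lem:tame}
Let $f$ be transcendental entire and let $\kappa>0$. If $f(z)\to\infty$ as $z\to\infty$ within the set $\{|f'|\leq\kappa\}$, then $f$ is tame.
\end{lem}

\begin{proof}
The condition on critical points is clear. Suppose that $f\to w\in\C$ along a curve tending to infinity. Let $\Omega_r$ be the component of $f^{-1}(B(w,r))$ that contains an end of this curve. The set $A=\{|f'|\leq\kappa,\ |f-w|\leq1\}$ is compact.

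We claim that $\Omega_r\cap A=\emptyset$ for small $r$. Otherwise some $z\in A$ belongs to all the sets $\overline{\Omega_r}$, and so $f(z)=w$. For small $r$, the component of $f^{-1}(B(w,r))$ containing $z$ is bounded. It meets $\Omega_r$ and hence equals $\Omega_r$, which is absurd.

So $|f'|>\kappa$ on $\Omega_r$ for small $r$. An inverse branch with values in $\Omega_r$ can therefore be continued along every rectifiable path in $B(w,r)$. It extends to a conformal isomorphism $B(w,r)\to\Omega_r$ with bounded derivative. This contradicts the unboundedness of $\Omega_r$.
\end{proof}

\subsection*{Connected preimages}

\begin{lem}[Joining preimages]\label{lem:joining}
Let $f$ be tame, and let $Y$ be the union of a locally finite family of pairwise disjoint Jordan half-planes.
\begin{enumerate}[(a)]
\item If $Y$ contains no critical values, then $f^{-1}(\C\setminus Y)$ is connected.
\item Let $D\subset\interior Y$ be a closed Jordan disc. Suppose that all critical points in $f^{-1}(Y)$ lie in the interior of a single component $\tilde D$ of $f^{-1}(D)$, of degree $d\geq2$. Let $\eta\subset\interior Y$ be a ray that meets $D$ exactly in its initial point. The $d$ lifts of $\eta$ starting on $\partial\tilde D$ divide $\C\setminus\tilde D$ into $d$ \emph{sectors}. Then any two points of $f^{-1}(\C\setminus Y)$ in the same sector can be joined by a path in $f^{-1}(\C\setminus Y)$.
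\end{enumerate}
\end{lem}

\begin{proof}
The set $f^{-1}(Y)$ is closed and locally connected, so its components form a locally finite family. A component without critical points is mapped homeomorphically onto one of the half-planes. Its boundary is therefore a single line.

In case (b), let $Y_0$ be the half-plane containing $D$, and let $Z\supset\tilde D$ be the one remaining component of $f^{-1}(Y)$. Since $Y_0\setminus D$ contains no critical values, $f\colon Z\to Y_0$ has degree $d$. The set $Y_0\setminus(D\cup\eta)$ is simply connected, so its preimage in $Z$ consists of $d$ homeomorphic copies. Each contains one of the boundary lines of $Z$. Every sector meets $Z$, so every sector contains exactly one boundary line of $Z$.

Join the two given points by a path, chosen within their sector in case (b). It meets only finitely many components of $f^{-1}(Y)$. Consider the first of these. The first and last points of the path in this component lie on the same boundary line. We replace the piece between them by an arc of that line, pushed slightly to the outside. Repeating this with the remainder of the path, we obtain a path that avoids $f^{-1}(Y)$.
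\end{proof}

The lemma and the facts \ref{F1} and \ref{F2} apply equally to $\Phi\circ f$, where $\Phi$ is a homeomorphism of the plane. By the critical points of this map we mean those of $f$.

\section{Entire functions with a thin tract}\label{sec:tracts}

The point of the following lemma is property \ref{item:crit}, which will locate the critical values that are created when $E$ is added to another function.

\begin{lem}[Thin tracts]\label{lem:tract}
Let $\sigma$ be an upright ray with initial point $p$, let $r,\eps>0$, and let $\Sigma$ be the closed $r$-neighbourhood of $\sigma$. Let $\varphi$ be an entire function. Then there are an entire function $E$ and a smooth function $h\colon\C\to\C$ such that
\begin{enumerate}[(a)]
\item\label{item:small} $\|h\|\leq\eps$, and $E=h$ on $\C\setminus\Sigma$;
\item\label{item:crit} if $|E'(z)|\leq3$, then $|E(z)-h(z)|\leq\eps$;
\item\label{item:return} $|\varphi(\zeta)+E(\zeta)|<1$ for some $\zeta\in B(p,r)$.
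\end{enumerate}
\end{lem}

\begin{proof}
Choose a domain $\Omega$ with $\sigma\subset\Omega\subset\Sigma$ that is bounded by a line and agrees with a vertical half-strip outside a bounded set. Let $\psi\colon\Omega\to\{|\im w|<\pi\}$ be the conformal isomorphism with $\psi(p)=0$ and $\re\psi(z)\to+\infty$ as $z\to\infty$. Set
\[ S_0=\{\re w>-1,\ |\im w|<2\pi/3\},\qquad S_1=\{\re w\geq-2,\ |\im w|\leq3\pi/4\}. \]
By the reflection principle, $\psi$ is asymptotically affine at infinity. So on the closed set $\psi^{-1}(S_1)$ each derivative of $\psi$ is bounded, and $|\psi'|$ is bounded away from zero.

Put $\Psi=e^\psi-1$. On $\psi^{-1}(S_1)$, each derivative of $\Psi$ is $O(1+|\Psi|)$, and there are $c,C>0$ with
\begin{equation}\label{eqn:Psi}
|\Psi'|\geq c,\qquad |\Psi''/\Psi'|\leq C,\qquad 1+|\Psi(z)|\geq c(1+|z|).
\end{equation}
On the transition region $A=\psi^{-1}(S_1\setminus S_0)$ we have
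\begin{equation}\label{eqn:decay}
\re\Psi\leq-\tfrac14(1+|\Psi|).
\end{equation}

Let $\chi\colon\C\to[0,1]$ be a smooth function with bounded derivatives that equals $1$ on $\psi^{-1}(S_0)$ and vanishes outside $\psi^{-1}(S_1)$. For $s>0$ define
\[ \rho_s=e^{s\Psi}\,\bar\partial\chi,\qquad u_s=\frac{1}{\pi z}*\rho_s,\qquad M_s=s\Psi'e^{s\Psi}. \]
Then $\bar\partial u_s=\rho_s$, so $\chi e^{s\Psi}-u_s$ is entire. Its derivative is the entire function
\[ E_s=\chi M_s+h_s,\qquad\text{where}\quad h_s=e^{s\Psi}\,\partial\chi-\partial u_s. \]
We show that $E_s$ and $h_s$ have the desired properties when $s$ is large.

By \eqref{eqn:Psi} and \eqref{eqn:decay}, the functions $\rho_s$ and $e^{s\Psi}\partial\chi$ tend to zero in the Schwartz space as $s\to\infty$. The function $\partial u_s$ is the convolution of $\rho_s$ with the principal value of $-1/(\pi z^2)$. Hence $\|\partial u_s\|$ is bounded by a Schwartz seminorm of $\rho_s$. (To see this for $|z|\geq 1$, split $\rho_s$ smoothly into a part supported in $B(0,|z|/2)$, where the kernel is $O(|z|^{-2})$, and a part supported outside $B(0,|z|/4)$, where $\rho_s$ and its derivatives decay rapidly.) So $\|h_s\|\to0$, which gives \ref{item:small}.

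By \eqref{eqn:decay}, $M_s\to0$ uniformly on $A$. So it suffices to check \ref{item:crit} on $\psi^{-1}(S_0)$. There $E_s=M_s+h_s$, and
\[ |M_s'|=|s\Psi'+\Psi''/\Psi'|\cdot|M_s|\geq(cs-C)|M_s|. \]
If $|E_s'(z)|\leq3$ and $s$ is large, it follows that $|M_s(z)|\leq4/(cs-C)\leq\eps$.

Finally, let $\Delta\subset B(p,r)\cap\psi^{-1}(S_0)$ be a disc centred at $p$. Since $\Psi(p)=0$, the function $\re\Psi$ takes both signs in $\Delta$. As $s\to\infty$, the function $\varphi+E_s$ tends to $\infty$ where $\re\Psi>0$, and to $\varphi$ where $\re\Psi<0$. So no sequence of these functions with $s\to\infty$ is normal in $\Delta$, and \ref{item:return} follows from Montel's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Apply the lemma with $\sigma=10+i[2,\infty)$, $r=1$, $\eps=1/10$ and $\varphi(z)=2z$, and set
\[ f(z)=2z+E(z)+\overline{E(\bar z)}. \]
Outside $\Sigma$ and its complex conjugate, $|f(z)-2z|\leq1/5$ and $|f'(z)-2|\leq1/5$. By \ref{item:return}, $f(z)-2z$ is unbounded, since it is small on a half-plane but not everywhere. So $f$ is transcendental.

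If $|f'(z)|\leq1/2$, then $z$ or $\bar z$ lies in $\Sigma$, and \ref{item:crit} shows that $|f(z)-2z|\leq3/10$. By Lemma~\ref{lem:tame}, $f$ is tame. Moreover, all critical values lie in $H^+=\{\re z>15\}$.

The half-planes $H^+$ and $H^-=\{\re z<-1\}$ are mapped into themselves, and their points tend to infinity. So they lie in invariant Baker domains $U^+$ and $U^-$. By Lemma~\ref{lem:joining}(a), $f^{-1}(H^+)$ is connected. It contains $H^+$, and hence lies in $U^+$. By \ref{F1}, every component of $f^{-1}(U^+)$ meets $f^{-1}(H^+)$. Thus $U^+$ is completely invariant.

Suppose that $U^+=U^-$. This domain is symmetric in the real axis, and simply connected by \ref{F3}. So it meets $\R$ in an interval, and therefore contains $\R$. But $f$ has a repelling fixed point in $[-1,1]$, a contradiction.
\end{proof}

\section{Perturbations of Fatou's function}\label{sec:fatou}

From now on,
\[ f_0(z)=z+10+e^{-z}. \]
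This function is tame by Lemma~\ref{lem:tame}. Its critical points are $2\pi ik$, with critical values $11+2\pi ik$, for $k\in\Z$.

\subsection*{Straightening the dynamics}
It is convenient to conjugate smooth, rather than only holomorphic, perturbations of $f_0$ to a translation.

\begin{lem}[Fatou coordinates]\label{lem:coordinate}
Let $\|h\|\leq1/100$ and $g=f_0+h$. There is a $2$-Lipschitz homeomorphism $\Phi=\Phi_h\colon\C\to\C$ such that $|\Phi(z)-z|\leq1/100$ everywhere, and
\begin{equation}\label{eqn:coordinate}
\Phi(g(z))=\Phi(z)+10\quad\text{and}\quad|\Phi(z)-z|\leq\frac{1}{20\re z}\qquad\text{for }\re z\geq5.
\end{equation}
Moreover, $|\Phi_{\tilde h}-\Phi_h|\leq\|\tilde h-h\|$ whenever also $\|\tilde h\|\leq1/100$.
\end{lem}

\begin{proof}
Let $x=\re z\geq5$ and $z_j=g^j(z)$, so that $\re z_j\geq x+9j$. Both $|g(z_j)-z_j-10|$ and $|Dg(z_j)-\mathrm{id}|$ are at most
\[ a_j=e^{-x-9j}+\frac{1}{100(x+9j)^2},\qquad\text{and}\qquad\sum_{j\geq0}a_j\leq\frac1{20x}\leq\frac1{100}. \]
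Hence $\Phi(z)=\lim_j(z_j-10j)$ exists and satisfies \eqref{eqn:coordinate}. Furthermore, $\Phi-\mathrm{id}$ is Lipschitz on $\{\re z\geq5\}$, with constant $e^{1/100}-1<1/50$. We extend $\Phi-\mathrm{id}$ to the left so that it is constant on horizontal half-lines. This preserves the Lipschitz constant, so $\Phi$ is a homeomorphism of $\C$.

Let $\tilde z_j$ be the orbit of $z$ under $f_0+\tilde h$. Then
\[ \Phi_{\tilde h}(z)-\Phi_h(z)=\sum_{j\geq0}\bigl(\Phi_h(\tilde z_{j+1})-\Phi_h(g(\tilde z_j))\bigr). \]
The $j$-th term has modulus at most $2\|\tilde h-h\|/(5+9j)^2$, and the last claim follows.
\end{proof}

\subsection*{Critical points and the principal branch}
An entire function $f$, together with a function $h$, is called \emph{admissible} if $\|h\|\leq1/100$ and $f=f_0+h$ on $\{\re z\leq15\}$. We then write
\[ G=\Phi_h\circ f, \]
so that $|G-f_0|\leq1/50$ on $\{\re z\leq15\}$. All our geometric constructions take place in the range of $G$.

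Fix $d\geq2$ for the remainder of the paper, and define
\begin{align*}
Q&=\{9<\re w<15,\ \im w>-2\},\\
R&=\{|\re w-11|\leq1,\ -1\leq\im w\leq2\pi(d-2)+1\},\\
R'&=\{|\re w-11|\leq\tfrac45,\ -\tfrac12\leq\im w\leq2\pi(d-2)+\tfrac12\}.
\end{align*}
We also write $R_m=R+2\pi im$. Note that the translates $Q+10j$, $j\in\Z$, are pairwise disjoint.

\begin{lem}[Mapping properties]\label{lem:mapping}
Let $f$ be admissible.
\begin{enumerate}[(a)]
\item For each $k\in\Z$, $f$ has exactly one critical point $c_k$ in $B(2\pi ik,1/10)$. It is simple, and $|G(c_k)-11-2\pi ik|<1/10$. There are no other critical points with real part less than $15$.
\item Every $w$ with $11.5\leq\re w\leq15$ has exactly one preimage under $G$ in the strip $\{1\leq\re z\leq6\}$. It depends continuously on $w$; we call it the \emph{principal} preimage.
\item For each $m\in\Z$, the points $c_m,\dots,c_{m+d-2}$ and the principal preimages of the points of $R_m$ lie in a single component $\tilde R_m$ of $G^{-1}(R_m)$. It is a closed Jordan disc, and $G\colon\tilde R_m\to R_m$ is a branched covering of degree $d$.
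\end{enumerate}
\end{lem}

\begin{proof}
Outside the discs $B(2\pi ik,1/10)$ we have $|f_0'(z)|=|1-e^{-z}|\geq0.09$. So (a) follows from Rouch\'e's theorem and the Taylor expansion of $f_0$ at $2\pi ik$. For (b), observe that $z\mapsto\Phi_h^{-1}(w)-10-e^{-z}-h(z)$ is a contraction of the strip into its interior.

For (c), we may suppose that $m=0$, as the estimates are the same for all $m$. Consider the union of the discs $B(2\pi ik,1/10)$ and the segments $[0,3/2]+2\pi ik$, for $0\leq k\leq d-2$, with the segment $3/2+i[0,2\pi(d-2)]$. This set is connected, and $G$ maps it into $R$. It contains $c_0,\dots,c_{d-2}$, and also the point $3/2$, which is the principal preimage of $G(3/2)$. By continuity of the principal branch, all points listed in (c) lie in one component $\tilde R_0$.

Let $R^+$ be the closed $1/10$-neighbourhood of $R$. The components of $f_0^{-1}(R^+)$ are compact and lie in $\{\re z<7\}$, and $G$ maps their boundaries outside $R$. So $\tilde R_0$ is compact and lies in $\{\re z<7\}$. By (a) it contains exactly $d-1$ critical points, all simple. The claim follows from the maximum principle and the Riemann--Hurwitz formula.
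\end{proof}

\section{Winding a cut}\label{sec:winding}

In this section, $f$ is admissible and tame, and we assume that
\begin{equation}\label{eqn:regular}
\text{the points $c_k$ are the only critical points that $G$ maps into $\overline Q$.}
\end{equation}
Let $D$ be a closed polygonal disc with $R'\subset\interior D$ and $D\subset R$. All critical values of $G$ in $R$ lie in $R'$. So $\tilde D=\tilde R_0\cap G^{-1}(D)$ is a closed disc that is mapped onto $D$ with degree $d$. Every other component of $G^{-1}(D)$ is mapped homeomorphically.

\begin{defn}[Cuts]\label{defn:cut}
A \emph{cut} is a pair $(D,\eta)$, where $D$ is as above and $\eta\subset Q$ is an upright ray with the following properties.
\begin{enumerate}[(a)]
\item The ray $\eta$ meets $D$ exactly in its initial point and contains no critical value of $G$. Its vertical end lies on $\{\re w=13\}$.
\item\label{item:principal} One of the $d$ lifts of $\eta$ that start on $\partial\tilde D$ is principal over the vertical end of $\eta$.
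\end{enumerate}
The \emph{sectors} of the cut are the $d$ domains into which these lifts divide $\C\setminus\tilde D$.
\end{defn}

For example, by Lemma~\ref{lem:mapping}(c) a cut is given by
\begin{equation}\label{eqn:firstcut}
D=R,\qquad\eta=[12,13]\cup\bigl(13+i[0,\infty)\bigr).
\end{equation}

\begin{prop}[Moving two points into the same sector]\label{prop:winding}
Let $(D,\eta)$ be a cut, and let $x,x'\notin G^{-1}(\overline Q)$. Let $A$ be a closed set, disjoint from $D\cup\eta$, such that $\im w$ is bounded above on $A\cap\{9\leq\re w\leq13\}$.

Then there is a cut $(D,\eta')$ with $\eta'\cap A=\emptyset$ such that $x$ and $x'$ lie in the same sector of $(D,\eta')$.
\end{prop}

\begin{proof}
The components of $G^{-1}(D)$ form a locally finite family of disjoint closed discs. So we can choose a path $\delta$ from $x$ to $x'$ that avoids them. It is enough to find $\eta'$ such that its $d$ lifts from $\partial\tilde D$ all have the same algebraic intersection number with $\delta$.

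Indeed, a closed curve in $\C\setminus\tilde D$ has the same intersection number with all of these lifts, namely its winding number around $\tilde D$. If $x$ and $x'$ were in different sectors, we could join them by a path in $\C\setminus\tilde D$ that crosses some of the lifts exactly once and misses the others. The intersection numbers of $\delta$ would then not all agree.

\smallskip\noindent\emph{The new ray.}
Choose $m$ so large that the sets $R$, $G(\delta)$ and $A\cap\{9\leq\re w\leq13\}$, as well as the part of $\eta$ before its vertical end, all lie below height $2\pi m-2$. Put $b=13+2\pi im$, and split $\eta$ at $b$ into an arc $\eta_*$ and a vertical half-line $\eta_\infty$. Let $s$ be the horizontal segment from $b$ to $12+2\pi im\in\partial R_m$. Then
\[ K=D\cup\eta_*\cup s\cup R_m \]
consists of two disjoint closed discs joined by an arc. It is disjoint from $A$, and $\partial K$ contains no critical values.

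Let $\omega$ be the positively oriented boundary of $D$, based at the initial point of $\eta$. Let $\ell$ be the loop at $b$ that follows $s$, runs once around $\partial R_m$ in the positive direction, and returns along $s$. One anticlockwise turn around $K$, beginning along the right-hand side of $\eta_*$, is then described by the loop $\eta_*\,\ell\,\eta_*^{-1}\omega$.

We let $\eta'$ start at the initial point of $\eta$ and spiral outwards around $K$ in this direction, for $d-1$ full turns, staying close to $K$. After this, $\eta'$ follows the right-hand side of $\eta_*$ once more, outside all previous turns. It joins $\eta_\infty$ slightly above $b$, and follows it to infinity. In this way we obtain an upright ray in $Q\setminus A$ that contains no critical values and meets $D$ only in its initial point. It is homotopic to
\begin{equation}\label{eqn:word}
\eta_*\,\bigl(\ell\,\eta_*^{-1}\,\omega\,\eta_*\bigr)^{d-1}\,\eta_\infty ,
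\end{equation}
by a compactly supported homotopy in $Q$ that fixes the initial point and avoids the critical values. The lifts of this homotopy avoid $x$ and $x'$. So we may use \eqref{eqn:word} to compute intersection numbers with $\delta$.

\smallskip\noindent\emph{The monodromy.}
Let $u$ and $t$ be the permutations of $G^{-1}(b)$ obtained by lifting the loops $\eta_*^{-1}\omega\,\eta_*$ and $\ell$, respectively. Let $P$ be the set of endpoints of those lifts of $\eta_*$ that start on $\partial\tilde D$. Let $P'$ be the set of initial points of those lifts of $s$ that end on $\partial\tilde R_m$. Both sets have $d$ elements. The map $u$ permutes $P$ cyclically and fixes all other points. Likewise, by \eqref{eqn:regular} and Lemma~\ref{lem:mapping}, $t$ permutes $P'$ cyclically and fixes all other points.

Let $a$ be the principal preimage of $b$. We claim that
\begin{equation}\label{eqn:PP}
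P\cap P'=\{a\}.
\end{equation}
We have $a\in P$ by Definition~\ref{defn:cut}\ref{item:principal}, and $a\in P'$ by Lemma~\ref{lem:mapping}(c). A second common point would give two disjoint lifts of the arc $\eta_*\cup s$ that join the disjoint discs $\tilde D$ and $\tilde R_m$. The bounded region between them would contain a component of $\C\setminus G^{-1}(K)$. This contradicts \ref{F2}, so \eqref{eqn:PP} holds.

\smallskip\noindent\emph{The intersection numbers.}
For $y\in G^{-1}(b)$, let $\iota(y)$ be the intersection number of $\delta$ with the lift of $\eta_*$ that ends at $y$. No lift of $\omega$, $\ell$ or $\eta_\infty$ meets $\delta$.

Consider a lift of \eqref{eqn:word} that starts on $\partial\tilde D$. Its first piece ends at some $y_0\in P$. After the $j$-th repetition of the bracket it is at the point $y_j=u(t(y_{j-1}))$. So its intersection number with $\delta$ is
\begin{equation}\label{eqn:sum}
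\iota(y_0)+\sum_{j=1}^{d-1}\bigl(\iota(y_j)-\iota(t(y_{j-1}))\bigr).
\end{equation}
Let $e\in\{0,\dots,d-1\}$ satisfy $u^e(y_0)=a$.

For $1\leq j\leq e$, the point $y_{j-1}$ lies in $P\setminus\{a\}$, and so is fixed by $t$. Hence $y_e=a$, and the terms of \eqref{eqn:sum} up to $j=e$ telescope to $\iota(a)$.

For $e<j\leq d-1$, we see inductively that $t(y_{j-1})=t^{j-e}(a)$. This point lies in $P'\setminus\{a\}$, and so is fixed by $u$. Hence $y_j=t(y_{j-1})$, and the remaining terms vanish.

Thus all $d$ lifts have the same intersection number $\iota(a)$ with $\delta$. Finally, the lift with $e=d-1$ satisfies $y_{d-1}=a$, and is therefore principal over $\eta_\infty$. So $(D,\eta')$ is a cut, and the proof is complete.
\end{proof}

\section{Construction of the function}\label{sec:construction}

We now prove Theorems~\ref{thm:main} and~\ref{thm:continua} together. Let $X$ be a full continuum with non-empty interior. After applying a homeomorphism of the plane, we may assume that
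\[ R'\subset\interior X\quad\text{and}\quad X\subset\interior R. \]
Choose sequences $(x_n)_{n\geq1}$ and $(q_n)_{n\geq1}$ that are dense in $\C$ and in $\partial X$, respectively, and in which each term occurs infinitely often. Set $x_0=10-10i$ and $B=B(20-10i,1)$. Every admissible function maps $x_0$ into $B$.

\subsection*{Overview of the recursive construction}
We construct admissible functions
\[ f_n=f_0+E_1+\dots+E_n. \]
Here $E_i$ and $h_i$ are obtained from Lemma~\ref{lem:tract}, using a ray $\sigma_i+10k_i$ and constants $r_i$ and $\eps_i$. The corresponding tract is denoted by $\Sigma_i$. We write
\[ g_n=f_0+h_1+\dots+h_n,\qquad\Phi_n=\Phi_{h_1+\dots+h_n},\qquad G_n=\Phi_n\circ f_n. \]
We also construct Jordan half-planes $T_i$, which record the positions of the tracts, a cut $(D_n,\eta_n)$, and a compact set $C_n$ of protected points. With
\[ Y_n=\{\re w\leq6\}\cup\bigcup_{i=1}^n\bigcup_{j=0}^{k_i}(T_i+10j), \]
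the following will hold for all $n\geq0$.
\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} The sets $T_1,\dots,T_n\subset Q$ are pairwise disjoint. Above some height, each is a vertical half-strip in $\{\re w>13\}$. The set $T_i$ contains the closed $4r_i$-neighbourhood of $\sigma_i$. The integers $k_i$ are strictly increasing, and
\[ r_i\leq1/i,\qquad k_i\geq1/r_i,\qquad\eps_i\leq\min(r_i/2,\,2^{-i}/100). \]
\item\label{I2} None of the points $G_n(c_k)$ lies in $T_1\cup\dots\cup T_n$.
\item\label{I3} The pair $(D_n,\eta_n)$ is a cut for $f_n$, with $X\subset\interior D_n$. The set $D_n\cup\eta_n$ is disjoint from $T_1\cup\dots\cup T_n$ and from $C_n+10\Z$.
\item\label{I4} $C_n\cap Y_n=\emptyset$.
\end{enumerate}

By \ref{I1}, the tracts $\Sigma_i\subset T_i+10k_i$ are pairwise disjoint and lie in $\{\re z>15\}$. So $f_n$ is indeed admissible. Moreover, \eqref{eqn:coordinate} shows that, for every $h$ with $\|h\|\leq1/100$,
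\begin{equation}\label{eqn:tractposition}
|\Phi_h(z)-z|\leq r_i\ \text{ for }z\in\Sigma_i,\qquad\text{and hence}\qquad\Phi_h(\Sigma_i)\subset T_i+10k_i.
\end{equation}
The next lemma shows in particular that Section~\ref{sec:winding} applies to $f_n$.

\begin{lem}[Location of the singular values]\label{lem:location}
If \ref{I1} holds, then $f_n$ is tame. Apart from the points $c_k$, every critical point of $f_n$ is mapped by $G_n$ into $T_i+10(k_i+1)$ for some $i\leq n$.
\end{lem}

\begin{proof}
Suppose that $|f_n'(z)|\leq1/20$. If $z$ lies in none of the tracts, then $|1-e^{-z}|\leq0.06$. So $z\in B(2\pi ik,1/10)$ for some $k$, and Lemma~\ref{lem:mapping}(a) describes the critical points there.

If $z\in\Sigma_i$, then $E_l=h_l$ near $z$ for all $l\neq i$. Hence $|E_i'(z)|\leq3$, and $|f_n(z)-g_n(z)|\leq\eps_i$ by Lemma~\ref{lem:tract}\ref{item:crit}. By Lemma~\ref{lem:coordinate},
\[ |G_n(z)-\Phi_n(z)-10|\leq2\eps_i\leq r_i. \]
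By \eqref{eqn:tractposition}, the point $G_n(z)$ is within distance $3r_i$ of $\sigma_i+10(k_i+1)$. So it belongs to $T_i+10(k_i+1)$.

In both cases $|f_n(z)-z|$ is bounded independently of $z$. So $f_n$ is tame by Lemma~\ref{lem:tame}.
\end{proof}

\subsection*{Details of the recursive construction}
For $n=0$ we take $C_0=\emptyset$ and the cut \eqref{eqn:firstcut}. Suppose that stage $n$ is complete.

\smallskip\noindent\textbf{Step 1. Joining $x_{n+1}$ to $x_0$.}
Suppose first that $f_n(x_{n+1})\in B$. Then $G_n(x_{n+1})$ and $G_n(x_0)$ have imaginary part less than $-8$ and real part greater than $18$. We apply Proposition~\ref{prop:winding} with
\[ A=T_1\cup\dots\cup T_n\cup(C_n+10\Z). \]
This gives a cut $(D_n,\eta')$, disjoint from $A$, for which $x_{n+1}$ and $x_0$ lie in the same sector.

Choose a Jordan half-plane $N\subset Q\setminus A$ whose interior contains $D_n\cup\eta'$. We take it so close to this set that it contains no critical values of $G_n$ other than those in $R'$, and so that it is a vertical half-strip above some height. Then
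\[ Y=Y_n\cup\bigcup_{j\geq0}(N+10j) \]
is the union of a locally finite family of pairwise disjoint Jordan half-planes. The sets $T_i+10(k_i+1)$ are disjoint from $Y$. So, by \ref{I2} and Lemma~\ref{lem:location}, the only critical points in $G_n^{-1}(Y)$ are $c_0,\dots,c_{d-2}$.

By Lemma~\ref{lem:joining}(b), there is a path $\delta_{n+1}$ from $x_{n+1}$ to $x_0$ with $G_n(\delta_{n+1})\cap Y=\emptyset$. We let $C_{n+1}$ be the union of $C_n$ with a compact neighbourhood of $G_n(\delta_{n+1})$ in $\C\setminus Y$. For $j<0$, the set $N+10j$ lies in $\{\re w\leq6\}$. Therefore
\begin{equation}\label{eqn:protected}
C_{n+1}\cap Y_n=\emptyset\qquad\text{and}\qquad(C_{n+1}+10\Z)\cap N=\emptyset.
\end{equation}

If $f_n(x_{n+1})\notin B$, we set $\eta'=\eta_n$ and $C_{n+1}=C_n$, and choose $N$ in the same way. Then \eqref{eqn:protected} holds also.

\smallskip\noindent\textbf{Step 2. The position of the next tract.}
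Choose $p_{n+1}\in(\interior D_n)\setminus X$ with $|p_{n+1}-q_{n+1}|<1/(n+1)$. Since $X$ is a full continuum, there is a closed polygonal disc $D_{n+1}\subset\interior D_n$ with $X\subset\interior D_{n+1}$ and $p_{n+1}\notin D_{n+1}$. We obtain $\eta_{n+1}$ by extending $\eta'$ backwards across the annulus between the two discs, avoiding $p_{n+1}$. This annulus contains no critical values, so $(D_{n+1},\eta_{n+1})$ is a cut for $f_n$.

Now choose an upright ray
\[ \sigma_{n+1}\subset(\interior N)\setminus(D_{n+1}\cup\eta_{n+1}) \]
that starts at $p_{n+1}$. To do so, we pass through the annulus to the right-hand side of $\eta_{n+1}$, and then follow $\eta_{n+1}$ closely to infinity. We thicken this ray to a Jordan half-plane $T_{n+1}\subset N\setminus(D_{n+1}\cup\eta_{n+1})$ as in \ref{I1}, and choose $r_{n+1}$ accordingly. Observe that $T_{n+1}$ is disjoint from the earlier $T_i$, from $C_{n+1}+10\Z$, and from the critical values of $G_n$.

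\smallskip\noindent\textbf{Step 3. The perturbation.}
We choose $k_{n+1}$ large, and then $\eps_{n+1}$ small, subject to \ref{I1}. We apply Lemma~\ref{lem:tract} to the ray $\sigma_{n+1}+10k_{n+1}$, with $\varphi=f_n$. This defines $f_{n+1}$, together with a point
\begin{equation}\label{eqn:zeta}
\zeta_{n+1}\in B(p_{n+1}+10k_{n+1},\,r_{n+1})\qquad\text{such that}\qquad|f_{n+1}(\zeta_{n+1})|<1.
\end{equation}
By these choices, we can make $f_{n+1}$ as close as we like to $f_n$ on any given compact set. We can also make $\Phi_{n+1}$ uniformly as close as we like to $\Phi_n$.

Condition \ref{I4} follows from \eqref{eqn:protected}. Above some height, $\eta_{n+1}$ and the $T_i$ lie in $\{\re w\geq13\}$. So by Lemma~\ref{lem:mapping}(a), only finitely many of the points $G_{n+1}(c_k)$ could possibly meet these sets. None of them does if the perturbation is small. Property \ref{item:principal} of a cut concerns only the lift of a compact arc that avoids the critical values, and so it also persists under small perturbations. Hence \ref{I2} and \ref{I3} hold at stage $n+1$.

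Finally, we take the perturbations so small that the open conditions
\begin{equation}\label{eqn:open}
G_n(\delta_i)\subset\interior C_i\qquad\text{and}\qquad|f_n(\zeta_i)|<1
\end{equation}
hold for all $n\geq i$, and also in the limit as $n\to\infty$. (The first is required only if $\delta_i$ is defined.) To achieve this, we fix a positive margin for each condition when it first appears, and allow the $n$-th perturbation to use at most a fraction $2^{-n-1}$ of it. This completes the recursive construction.

\subsection*{Analysis of the construction}
The tracts $\Sigma_n$ tend to infinity, and $\sum\|h_n\|\leq1/100$. So the $f_n$ converge locally uniformly to an entire function $f$, which is admissible with $h=\sum h_n$. It is transcendental, since $f-f_0$ is bounded on the left half-plane.

Write $g=f_0+h$, $\Phi=\Phi_h=\lim\Phi_n$ and $Y_\infty=\bigcup_nY_n$. Then $f=g$ outside the tracts. By construction, $X$ and all the sets $C_n$ are disjoint from $Y_\infty$.

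\begin{lem}[Orbits that avoid the tracts]\label{lem:orbits}
If $\Phi(z)\notin Y_\infty$, then $\Phi(f^j(z))=\Phi(z)+10j$ for all $j\geq0$. In particular, $\Phi^{-1}(\Omega)\subset F(f)$ for every open set $\Omega$ that is disjoint from $Y_\infty$.
\end{lem}

\begin{proof}
We have $\re\Phi(z)>6$, and hence $\re z>5$. Suppose that $g^j(z)\in\Sigma_n$ for some $j$ and $n$. By \eqref{eqn:coordinate} and \eqref{eqn:tractposition}, it follows that $\Phi(z)\in T_n+10(k_n-j)$. Since $\re\Phi(z)>6$, we must have $j\leq k_n$. So $\Phi(z)\in Y_\infty$, a contradiction. Thus the orbits of $z$ under $f$ and $g$ agree. In particular, $f^j\to\infty$ uniformly on $\Phi^{-1}(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:continua}]
\emph{The completely invariant component.}
The quadrant $\{\re w>6,\ \im w<-2\}$ is disjoint from $Y_\infty$. By Lemma~\ref{lem:orbits}, its preimage under $\Phi$ lies in an invariant Baker domain $U$. This domain contains $x_0$ and $B$.

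Let $U'$ be a component of $f^{-1}(U)$. By \ref{F1}, the open set $U'\cap f^{-1}(B)$ is non-empty, so it contains a term $x$ of the sequence $(x_n)$. We have $f_n(x)\in B$ for all large $n$, and $x=x_{n+1}$ for infinitely many $n$. So for some $n$, Step 1 has produced a path $\delta_{n+1}$ from $x$ to $x_0$.

By \eqref{eqn:open}, we have $\Phi(f(\delta_{n+1}))\subset\interior C_{n+1}$. By Lemma~\ref{lem:orbits}, the path $f(\delta_{n+1})$, and hence also $\delta_{n+1}$, lies in $F(f)$. So $x\in U$, and therefore $U'\subset U$. We have shown that $U$ is completely invariant.

\smallskip\noindent\emph{The wandering continuum.}
Put $\theta=\Phi^{-1}$. By Lemma~\ref{lem:orbits}, we have $\theta(\interior X)\subset F(f)$. Moreover, $f^j$ maps $\theta(X)$ homeomorphically onto $\theta(X+10j)$. These sets are pairwise disjoint and tend to infinity.

To see that $\theta(\partial X)\subset J(f)$, consider the points
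\[ z_n=\theta\bigl(\Phi(\zeta_n)-10k_n\bigr). \]
By \eqref{eqn:tractposition} and \eqref{eqn:zeta}, we have $|\Phi(z_n)-p_n|\leq2r_n$, and in particular $\Phi(z_n)\in T_n$. For $0\leq j<k_n$, the point $\Phi(g^j(z_n))$ lies in $T_n+10j$. This set is disjoint from $T_i+10k_i$ for every $i$, so $g^j(z_n)$ lies in none of the tracts. Hence
\[ f^{k_n}(z_n)=\zeta_n\qquad\text{and}\qquad|f^{k_n+1}(z_n)|<1. \]
Every point of $\theta(\partial X)$ tends to infinity under iteration, and is the limit of a subsequence of $(z_n)$. So the iterates are not equicontinuous at such a point, and $\theta(\partial X)\subset J(f)$.

Since $J(f)$ is invariant, also $\theta(\partial X+10j)\subset J(f)$ for all $j\geq0$. So each component of $\theta(\interior X+10j)$ is a Fatou component. It follows that the components of $\theta(\interior X)$ are wandering domains.

\smallskip\noindent\emph{The critical points.}
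Let $V$ be the component of $\theta(\interior X)$ that contains $\theta(R')$. It is simply connected, since $X$ is full. By Lemma~\ref{lem:mapping}, the map $f\colon\tilde R_0\to\theta(R)$ is a branched covering of degree $d$ between closed discs, and all of its critical values lie in $V$. Hence $W=\tilde R_0\cap f^{-1}(V)$ is connected, and $f\colon W\to V$ is proper of degree $d$. As a component of $f^{-1}(V)$, the domain $W$ is a Fatou component, and it is wandering because $V$ is.

In particular, $f$ is not univalent on $W$, and the critical values $f(c_0),\dots,f(c_{d-2})\in V$ do not belong to $U$. This completes the proof.
\end{proof}

\end{document}
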